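\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{esint}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{theoL}{Theorem}
\renewcommand{\thetheoL}{\Alph{theoL}}
\newtheorem*{ThmG}{Gromov--Ruh Theorem}
\newtheorem*{ThmC}{Chen--Wei--Ye Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Ricci Flow and the Sharp Exponent for Almost Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p>(n-1)/2$. We prove that a closed $n$-manifold is infranil if it carries a metric for which $r^2(\fint_{B(x,r)}|Rm|^p)^{1/p}$ is small on all balls of radius at most the diameter. No Sobolev constant, volume bound or lower Ricci bound enters. The case $p=n/2$ contains the theorem of Chen, Wei and Ye. The range of $p$ is optimal for $n\geq4$: at $p=(n-1)/2$ every closed manifold carries such metrics. The proof goes through a spectral version of the Gromov--Ruh Theorem, which we obtain from a maximum principle for the Ricci flow.
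\end{abstract}

\maketitle

\section{Introduction}

Throughout, manifolds are closed, connected and of dimension $n\geq3$, and metrics are smooth. We write $D$ for the diameter, $\lambda_1$ for the first positive eigenvalue of $-\Delta$, $|E|$ for the volume of a set $E$, and $\fint$ for an average. Gromov called a manifold \emph{almost flat} if it carries metrics with $D^2\sup|Rm|$ arbitrarily small. An \emph{infranil manifold} is a compact quotient of a simply connected nilpotent Lie group $G$ by a discrete, freely acting subgroup of $G\rtimes\Phi$, where $\Phi$ is a finite group of automorphisms of $G$.

\begin{ThmG}[\cite{Gro,Ruh}]
There is $\epsilon_n>0$ such that every Riemannian $n$-manifold with $D^2\sup|Rm|\leq\epsilon_n$ is diffeomorphic to an infranil manifold. Conversely, infranil manifolds are almost flat.
\end{ThmG}

An $L^p$ version with $p>n/2$ is due to Dai, Petersen and Wei \cite{DPW}. The exponent $n/2$ was reached by Chen, Wei and Ye, who weighted the curvature by the least constant $C_S$ in the Sobolev inequality
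\begin{equation}\label{sob}
\|\phi\|_{\frac{2n}{n-2}}\leq C_S\|\nabla\phi\|_2+|M|^{-1/n}\|\phi\|_2 .
\end{equation}

\begin{ThmC}[\cite{CWY}]
If $\|Rm\|_{n/2}\,C_S^2$ is smaller than a positive dimensional constant, then $M$ is diffeomorphic to an infranil manifold.
\end{ThmC}

In this paper we remove the Sobolev constant and go below the exponent $n/2$. Curvature will be measured by its averages over balls.

\begin{Def}
For a function or tensor $F$, $1\leq p\leq\infty$ and $\rho>0$, put
\[
[F]_{p,\rho}=\sup_{x\in M,\ 0<r\leq\rho}\ r^2\Big(\fint_{B(x,r)}|F|^p\Big)^{1/p},
\qquad [F]_p=[F]_{p,D}.
\]
\end{Def}

The Morrey norm $[Rm]_p$ is scale invariant and nondecreasing in $p$, and $[Rm]_\infty=D^2\sup|Rm|$. Our main result is the following.

\begin{theoL}\label{A}~
\begin{enumerate}[1)]
\item For $n\geq3$ and $p>\frac{n-1}2$ there is $\eps(n,p)>0$ such that an $n$-manifold is diffeomorphic to an infranil manifold if and only if it carries a metric with
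\[
[Rm]_p\leq\eps(n,p).
\]
\item If $n\geq4$ and $1\leq p\leq\frac{n-1}2$, then every $n$-manifold carries metrics with $[Rm]_p$ arbitrarily small.
\end{enumerate}
\end{theoL}

Every metric satisfies
\begin{equation}\label{compare}
[Rm]_{n/2}\leq c(n)\,\|Rm\|_{n/2}\,C_S^2,
\end{equation}
so the Chen--Wei--Ye Theorem follows from the case $p=n/2$. For $p<n/2$ there are metrics with $[Rm]_p$ arbitrarily small and $\|Rm\|_{n/2}C_S^2$ arbitrarily large. Both facts are checked in Remark \ref{R1}.

Theorem \ref{A} rests on a second characterization of infranil manifolds, which involves no exponent.

\begin{theoL}\label{B}
For $n\geq3$ there is $\eps_n>0$ such that an $n$-manifold is diffeomorphic to an infranil manifold if and only if it carries a metric with
\begin{equation}\label{spec}
\int_M|Rm|\,\phi^2\leq\eps_n\int_M\big(|\nabla\phi|^2+\lambda_1\phi^2\big)\qquad\text{for all }\phi\in W^{1,2}(M).
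\end{equation}
\end{theoL}

For $n\geq4$ the theorem becomes false if $\lambda_1$ is replaced by $D^{-2}$; see Remark \ref{R2}. The tool behind Theorem \ref{B} is the Ricci flow $\partial_tg=-2Ric$, which turns out to preserve inequalities of this type.

\begin{theoL}\label{C}
There is $c_0=c_0(n)\geq1$ with the following property. Let $0<\eps\leq1/(4nc_0)$ and $\kappa>0$, and suppose that $(M,g_0)$ satisfies
\begin{equation}\label{form}
\int_M|Rm|\,\phi^2\leq\eps\int_M\big(|\nabla\phi|^2+\kappa\phi^2\big)\qquad\text{for all }\phi\in W^{1,2}(M).
\end{equation}
Then the Ricci flow with $g(0)=g_0$ exists up to and including the time $T_0=1/(16c_0\eps\kappa)$. For $0<t\leq T_0$ we have
\begin{equation}\label{decay}
|Rm|\leq\eps\Big(\frac{4n}t+8\kappa\Big),
\end{equation}
and $g(t)$ satisfies \eqref{form} with $4\kappa$ in place of $\kappa$.
\end{theoL}

By \eqref{sob} and H\"older's inequality, \eqref{form} always holds with $\eps=2\|Rm\|_{n/2}C_S^2$ and $\kappa=C_S^{-2}|M|^{-2/n}$. Thus Theorem \ref{C} contains the existence statement and the pointwise estimate of \cite[Theorem B]{CWY}. Its proof uses neither Perelman's entropy nor Moser iteration.

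To pass from $[Rm]_p$ to \eqref{spec} we need volume doubling and a Poincar\'e inequality. These come from the next theorem, which concerns only the least function $Ric_-\geq0$ with $Ric\geq-Ric_-\,g$.

\begin{theoL}\label{D}
For $p>\frac{n-1}2$ and $N>n$ there are $\delta>0$ and $A\geq1$, depending only on $n,p,N$, with the following property. If $[Ric_-]_{p,\rho}\leq\delta$, then for all $x\in M$, $0<r\leq\rho$ and $\phi\in W^{1,2}(M)$,
\begin{equation}\label{PI}
|B(x,2r)|\leq A|B(x,r)|,\qquad
\inf_{c\in\mathbb R}\int_{B(x,r)}(\phi-c)^2\leq Ar^2\int_{B(x,2r)}|\nabla\phi|^2 .
\end{equation}
Moreover $|B(x,R)|\leq A(R/r)^N|B(x,r)|$ for $0<r\leq R\leq\rho$.
\end{theoL}

Here too the range of $p$ is optimal for $n\geq4$. Once the Ricci curvature is controlled from below, any exponent above $1$ suffices for the full curvature tensor.

\begin{theoL}\label{E}
Let $q>1$. Assume either that $D^2Ric\geq-\kappa g$, or that $[Ric_-]_p\leq\delta$ for some $p>\frac{n-1}2$, where $\delta$ is given by Theorem \ref{D} with $N=n+1$. There is $\eps>0$, depending only on $n$, $q$ and on $\kappa$ or $p$ respectively, such that $M$ is diffeomorphic to an infranil manifold whenever
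\begin{equation}\label{either}
[Rm]_q\leq\eps\qquad\text{or}\qquad\sup_{x\in M}\int_0^Dr\Big(\fint_{B(x,r)}|Rm|\Big)dr\leq\eps .
\end{equation}
\end{theoL}

By the Bishop--Gromov inequality, the case $q=n/2$ contains \cite[Theorem C]{CWY}. The second condition in \eqref{either} is modelled on the almost flat theorem of Chan and Lee \cite[Section 7]{CL}, who combine the smallness of an integral of curvature averages with a pointwise lower curvature bound.

We now comment on other related work and on the ideas that we borrow. The Ricci flow of metrics with small $L^{n/2}$ curvature has been developed further in \cite{CCL,CM1,Mar,CM2}, under a Sobolev inequality or an entropy bound. The Morrey condition in \cite{CM2} is an additional hypothesis on the first derivatives of the metric and plays a different role from ours. In another direction, Kapovitch \cite{Kap} and Honda and Zhang \cite{HZ} extend the Gromov--Ruh Theorem to weighted and synthetic spaces with an upper sectional curvature bound.

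In the proof of Theorem \ref{C}, curvature terms are absorbed by the Hessian of an auxiliary function. This device goes back to Li and Yau \cite{LY} and to Perelman's scalar curvature estimate for the K\"ahler--Ricci flow \cite{ST}. Theorem \ref{D} should be compared with the volume comparison of Petersen and Wei \cite{PW} for $p>n/2$, and with Carron's results under a Kato condition \cite{Car1}. Its proof uses the conformal change by which Carron, Mondello and Tewodrose \cite{CMT} turn a Kato bound into a Bakry--\'Emery bound; see also \cite{Car2}. In the Kato setting the conformal factor is uniformly bounded, and in ours it need not be. We control its integral along geodesics instead, by induction on the scale, and this is where $(n-1)/2$ appears. Trace inequalities on curves were used to estimate distances by Allen and Bryden \cite{AB}. The examples in Theorem \ref{A}, 2) shrink the metric along a curve, an idea taken from the scalar curvature examples of Lee, Naber and Neumayer \cite{LNN} and of Kazaras and Xu \cite{KX}.

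Theorem \ref{A} decides every pair $(n,p)$ with $n\geq3$ and $p\geq1$ except $(3,1)$. We do not know what happens in that case.

\section{Preliminaries}

Along a Ricci flow write $\Box=\partial_t-\Delta_{g(t)}$. Fix $c_0=c_0(n)\geq1$ such that
\begin{equation}\label{evol}
|Ric|,\ |R|\leq c_0|Rm|,\qquad \Box|Rm|^2\leq-2|\nabla Rm|^2+2c_0|Rm|^3 .
\end{equation}
The flow can be continued as long as $|Rm|$ stays bounded. If $\Box f=0$, then
\begin{equation}\label{heat}
\Box|\nabla f|^2=-2|\nabla^2f|^2,\qquad \Box\Delta f=2\langle Ric,\nabla^2f\rangle .
\end{equation}
For these standard facts see \cite{Ham,CLN}. We also need Cheng's estimate \cite{Che}: if $Ric\geq-kg$ with $k\geq0$, then
\begin{equation}\label{cheng}
\lambda_1\leq c(n)(k+D^{-2}).
\end{equation}

\begin{Def}
A Riemannian manifold is \emph{$A$-regular up to scale $\rho$} if \eqref{PI} holds for all $x$, all $\phi$ and all $0<r\leq\rho$.
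\end{Def}

A manifold which is $A$-regular up to scale $D$ satisfies $\lambda_1\geq1/(AD^2)$. By the Bishop--Gromov inequality and Buser's inequality \cite{Bus}, a manifold with $D^2Ric\geq-\kappa g$ is $A(n,\kappa)$-regular up to scale $D$. Let $P_t=e^{t\Delta}$ be the heat semigroup of a fixed metric and $H_t$ its symmetric kernel.

\begin{Thm}[\cite{Gri,SC1}]\label{gauss}
If $(M,g)$ is $A$-regular up to scale $1$, there is $C=C(n,A)$ such that
\[
H_t(x,y)\leq\frac C{|B(y,\sqrt t)|}\exp\Big(-\frac{d(x,y)^2}{Ct}\Big)\qquad\text{for }0<t\leq1 .
\]
\end{Thm}

\begin{Lem}\label{sum}
Let $(M,g)$ be $A$-regular up to scale $1$. For $b>0$, $0<r\leq1$ and $F\geq0$,
\[
\int_M\frac{e^{-b\,d(x,y)^2/r^2}}{|B(y,r)|}F(y)\,dy\leq C(A,b)\sup_{z\in M}\fint_{B(z,r)}F .
\]
\end{Lem}

\begin{proof}
Let $Z$ be a maximal $r/8$-separated set. If $z,z'\in Z$ and $d(z,z')\leq3r/8$, then $B(z',r/16)\subset B(z,r/2)\subset B(z',r)$. By doubling, each $z$ has at most $A^4$ such neighbours $z'$, itself included. Chaining along geodesics shows that at most $A^{32j}$ points of $Z$ lie within distance $jr$ of $x$. The balls $B(z,r)$, $z\in Z$, cover $M$, and $|B(z,r)|\leq A|B(y,r)|$ for $y\in B(z,r)$. Hence we may take $C(A,b)=A\sum_{j\geq1}A^{32j}e^{-b(j-2)_+^2}$.
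\end{proof}

Put $\langle F\rangle_q=\sup_z(\fint_{B(z,1)}|F|^q)^{1/q}$. On a manifold which is $A$-regular up to scale $1$ we obtain, for $F\geq0$,
\begin{gather}
P_tF\leq C(n,A)\sup_z\fint_{B(z,\sqrt t)}F\qquad(0<t\leq1),\label{Pt}\\
\int_{B(x,2)}F\leq C_1|B(x,1)|\,\langle F\rangle_1,\qquad C_1=C_1(A).\label{cover}
\end{gather}
For \eqref{cover}, note that $|B(y,1)|\leq A^2|B(x,1)|$ when $y\in B(x,2)$.

Next let $\nu>n$. The Bakry--\'Emery tensor of a metric $\tilde g$ with a measure $\tilde m=e^{-\psi}dv_{\tilde g}$ is
\[
\widetilde{Ric}_\nu=Ric_{\tilde g}+\tilde\nabla^2\psi-\frac{d\psi\otimes d\psi}{\nu-n}.
\]
We denote $\tilde g$-balls by $\tilde B$. The weighted forms of the Bishop--Gromov and Buser inequalities read as follows. For the first see \cite{Qia}; for the second see \cite{LV}, together with \cite{HK} for the passage from the weak $L^1$ inequality to the form stated here.

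\begin{Thm}\label{BE}
There is $C_0=C_0(\nu)\geq1$ such that, if $\widetilde{Ric}_\nu\geq-k\tilde g$ and $0<r\leq R\leq k^{-1/2}$, then
\begin{gather*}
\tilde m(\tilde B(x,R))\leq C_0(R/r)^\nu\,\tilde m(\tilde B(x,r)),\\
\inf_c\int_{\tilde B(x,R)}(\phi-c)^2\,d\tilde m\leq C_0R^2\int_{\tilde B(x,R)}|d\phi|_{\tilde g}^2\,d\tilde m .
\end{gather*}
\end{Thm}

As in \cite{CMT}, we apply this to $\tilde g=e^{2h}g$ and $\tilde m=e^{2h}dv_g$, so that $\psi=(n-2)h$. The formulas for a conformal change give
\begin{equation}\label{time}
\widetilde{Ric}_\nu=Ric-(\Delta h)g-\frac{(n-2)(\nu-2)}{\nu-n}\,dh\otimes dh,\qquad
|d\phi|^2_{\tilde g}\,d\tilde m=|d\phi|_g^2\,dv_g .
\end{equation}

\section{Some Pointwise Estimates for $Rm$}

In this section $g_0$, $\eps$, $\kappa$ and $T_0$ are as in Theorem \ref{C}, and $g(t)$, $t\in[0,T)$, is the maximal Ricci flow starting at $g_0$.

\subsection{}
Consider the smooth positive function
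\[
W=(\eps^{-2}|Rm|^2+\kappa^2)^{1/2}.
\]
Since $|\nabla W|\leq\eps^{-1}|\nabla Rm|$, it follows from \eqref{evol} that
\begin{equation}\label{W}
\Box W\leq c_0\eps W^2 .
\end{equation}
We have $W\leq\eps^{-1}|Rm|+\kappa$. So by \eqref{form}, the lowest eigenvalue of $-\Delta-W$ at time $0$ is at least $-2\kappa$. Let $e^{f_0}$ be a positive eigenfunction for this eigenvalue. Then
\begin{equation}\label{init}
\Delta f_0+|\nabla f_0|^2+W\leq2\kappa\qquad\text{at }t=0 .
\end{equation}
Let $f$ solve $\Box f=0$ with $f(0)=f_0$, and set
\[
Q=|\nabla f|^2+W,\qquad S=\Delta f+Q .
\]

\begin{Lem}\label{max}
For $t\in(0,T_0]\cap(0,T)$ we have $S\leq4\kappa$ and $Q\leq8\kappa+4n/t$.
\end{Lem}

\begin{proof}
We have $0<W\leq Q$ and $c_0\eps\leq1/(4n)$. Hence \eqref{heat} and \eqref{W} give
\begin{align*}
\Box Q&\leq-2|\nabla^2f|^2+c_0\eps Q^2,\\
\Box\Delta f&\leq|\nabla^2f|^2+|Ric|^2\leq|\nabla^2f|^2+c_0\eps Q^2 .
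\end{align*}
Now use $|\nabla^2f|^2\geq(\Delta f)^2/n=(Q-S)^2/n$ and $Q^2\leq2(Q-S)^2+2S^2$. Adding the two inequalities, we obtain
\[
\Box S\leq-\frac1n(Q-S)^2+4c_0\eps\big((Q-S)^2+S^2\big)\leq4c_0\eps S^2 .
\]
By \eqref{init} and the maximum principle, $S\leq2\kappa/(1-8c_0\eps\kappa t)\leq4\kappa$ for $t\leq T_0$.

At a point where $Q\geq8\kappa$ we now have $Q-S\geq Q/2$, and therefore
\[
\Box Q\leq-\frac2n(Q-S)^2+c_0\eps Q^2\leq-\frac{Q^2}{4n}.
\]
The function $y(t)=8\kappa+4n/t$ exceeds $\max Q$ for small $t$ and satisfies $y'>-y^2/(4n)$. At a first point where $Q=y$ we would have $y'\leq\Box Q\leq-y^2/(4n)$. So there is no such point.
\end{proof}

For any function $\phi$, integration by parts and the bound $S\leq4\kappa$ give
\[
\int_MW\phi^2\leq\int_M\big(4\kappa\phi^2+2\phi\langle\nabla\phi,\nabla f\rangle-\phi^2|\nabla f|^2\big)\leq\int_M\big(|\nabla\phi|^2+4\kappa\phi^2\big).
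\]
Thus at all times $t\in[0,T_0]\cap[0,T)$,
\begin{equation}\label{formt}
\int_M|Rm|\,\phi^2\leq\eps\int_M\big(|\nabla\phi|^2+4\kappa\phi^2\big).
\end{equation}

\subsection{}
The inequality \eqref{formt} also controls the first eigenvalue.

\begin{Lem}\label{eig}
The function $\lambda(t)=\lambda_1(g(t))$ is locally Lipschitz, and
\[
|\lambda'|\leq7c_0\eps\,\lambda(\lambda+4\kappa)\qquad\text{a.e. on }[0,T_0]\cap[0,T).
\]
\end{Lem}

\begin{proof}
The eigenvalue is the minimum of the quotient $\int|\nabla\phi|^2/\inf_c\int(\phi-c)^2$, so it is locally Lipschitz in $t$. Let $t>0$ be a point of differentiability, and let $\phi$ be a first eigenfunction of $g(t)$ with $\int\phi^2=1$. The quotient of this fixed function with respect to $g(s)$ is at least $\lambda(s)$, with equality at $s=t$. The two derivatives therefore agree at $t$:
\[
\lambda'=\int_M\big(2Ric(\nabla\phi,\nabla\phi)-R|\nabla\phi|^2+\lambda R\phi^2\big).
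\]
Put $X=\int|Rm||\nabla\phi|^2$. Apply \eqref{formt} to $|\nabla\phi|$ and use Bochner's formula:
\[
X\leq\eps\Big(\int_M|\nabla^2\phi|^2+4\kappa\lambda\Big)\leq\eps\big(\lambda^2+c_0X+4\kappa\lambda\big).
\]
Hence $X\leq2\eps\lambda(\lambda+4\kappa)$. Also $\int|Rm|\phi^2\leq\eps(\lambda+4\kappa)$ by \eqref{formt}. The lemma follows from $|\lambda'|\leq3c_0X+c_0\lambda\int|Rm|\phi^2$.
\end{proof}

\section{Some Integral Estimates for Potentials}

In this section the metric is fixed. The first lemma is a form of the Fefferman--Phong inequality \cite{Fef}; see \cite{Lan} for versions on manifolds.

\begin{Lem}\label{FP}
Let $1<p<\infty$, and let $(M,g)$ be $A$-regular up to scale $\rho$. There is $C_2=C_2(n,A,p)$ such that for all bounded measurable $U\geq0$ and all $\phi\in W^{1,2}(M)$,
\[
\int_MU\phi^2\leq C_2\,[U]_{p,\rho}\int_M\big(|\nabla\phi|^2+\rho^{-2}\phi^2\big).
\]
\end{Lem}

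A proof is given in the appendix. The next lemma produces the conformal factor.

\begin{Lem}\label{pot}
Let $N>3$ and $\frac{N-1}2<p<\infty$. Suppose that $(M,g)$ is $A$-regular up to scale $1$, and that
\begin{equation}\label{dim}
|B(x,1)|\leq Ar^{-N}|B(x,r)|\qquad\text{for all }x\in M,\ 0<r\leq1 .
\end{equation}
Put $K=C_1+2$, with $C_1$ from \eqref{cover}. For each $\eta>0$ there is $\delta_1=\delta_1(n,A,N,p,\eta)>0$ with the following property. If $U\geq0$ is smooth and $[U]_{p,1}\leq\delta_1$, then the equation
\begin{equation}\label{veq}
(K-\Delta)v=U(1+v)
\end{equation}
has a smooth solution $v\geq0$ which satisfies
\begin{equation}\label{vest}
\int_{B(x,2)}v\leq\eta\,|B(x,1)|,\qquad\int_\gamma v\leq\eta
\end{equation}
for every $x\in M$ and every minimizing geodesic $\gamma$ of length at most $1$.
\end{Lem}

\begin{proof}
Fix $q$ with $\frac{N-1}2<q<p$, and an even integer $s\geq2$ with $\frac1p+\frac1s\leq\frac1q$. We require $C_2\delta_1\leq1/s$. By Lemma \ref{FP} the operator $K-\Delta-U$ is then positive definite, so \eqref{veq} has a unique smooth solution. Testing the equation with the negative part of $v$ shows that $v\geq0$.

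\emph{Step 1: the estimate on balls.} Let $0\leq\chi\leq1$ be a $1$-Lipschitz function which equals $1$ on $B(x,1)$ and vanishes outside $B(x,2)$. Put $z=v^{s/2}$ and $\psi=\chi z$. Since $4(s-1)/s^2\geq2/s$,
\begin{align*}
\langle\nabla v,\nabla(\chi^2v^{s-1})\rangle
&=\frac{4(s-1)}{s^2}\chi^2|\nabla z|^2+\frac4s\chi z\langle\nabla\chi,\nabla z\rangle\\
&\geq\frac2s\big(|\nabla\psi|^2-v^s|\nabla\chi|^2\big).
\end{align*}
Test \eqref{veq} with $\chi^2v^{s-1}$, and use $v^{s-1}\leq1+v^s$ and Lemma \ref{FP}:
\begin{align*}
K\int\psi^2+\frac2s\int|\nabla\psi|^2
&\leq\int_{B(x,2)}v^s+\int U(\chi^2+2\psi^2)\\
&\leq\int_{B(x,2)}v^s+2C_2\delta_1\Big(|B(x,2)|+\int\big(|\nabla\psi|^2+\psi^2\big)\Big).
\end{align*}
As $2C_2\delta_1\leq2/s\leq1$, this and \eqref{cover} yield
\[
(K-1)\fint_{B(x,1)}v^s\leq C_1\big(\langle v\rangle_s^s+2C_2\delta_1\big).
\]
Taking the supremum over $x$, we get $\langle v\rangle_s^s\leq2C_1C_2\delta_1$. For small $\delta_1$ this gives $\langle v\rangle_s\leq1$ and, by \eqref{cover}, the first estimate in \eqref{vest}. By H\"older's inequality, $F=U(1+v)$ satisfies
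\begin{equation}\label{Fq}
\langle F\rangle_q\leq\langle U\rangle_p\langle1+v\rangle_s\leq2\delta_1 .
\end{equation}

\emph{Step 2: the estimate on geodesics.} Parametrize $\gamma$ by arc length $\sigma$, starting at $x=\gamma(0)$. Given $y\in M$, let $\gamma(\sigma_0)$ be a point of $\gamma$ nearest to $y$. Because $\gamma$ is minimizing, $|\sigma-\sigma_0|\leq2d(\gamma(\sigma),y)$. Also $d(\gamma(\sigma),y)^2\geq\frac12d(x,y)^2-1$. Hence for $0<t\leq1$,
\[
\frac{d(\gamma(\sigma),y)^2}t\geq\frac{(\sigma-\sigma_0)^2}{8t}+\frac{d(x,y)^2}4-\frac12 .
\]
Theorem \ref{gauss} and \eqref{dim} now give, with constants depending only on $n$ and $A$,
\[
\int H_t(\gamma(\sigma),y)\,d\sigma\leq\frac{C\sqrt t\,e^{-d(x,y)^2/C}}{|B(y,\sqrt t)|}\leq CA\,t^{-\frac{N-1}2}\,\frac{e^{-d(x,y)^2/C}}{|B(y,1)|}.
\]
Multiply by $F(y)^q$ and integrate in $y$. Jensen's inequality and Lemma \ref{sum} give
\[
\int_\gamma P_tF\leq\Big(\int_\gamma P_t(F^q)\Big)^{1/q}\leq Ct^{-\frac{N-1}{2q}}\langle F\rangle_q\qquad(0<t\leq1).
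\]
For $t\geq1$ we have $P_tF\leq\sup P_1F\leq C\langle F\rangle_q$ by \eqref{Pt}. Since $v=\int_0^\infty e^{-Kt}P_tF\,dt$ and $N-1<2q$, we conclude from \eqref{Fq} that $\int_\gamma v\leq C(n,A,N,p)\,\delta_1$. This is at most $\eta$ for small $\delta_1$.
\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{C}]
Since $|Rm|\leq\eps W\leq\eps Q$, Lemma \ref{max} gives \eqref{decay} on $(0,T_0]\cap(0,T)$. If $T\leq T_0$, the curvature would stay bounded as $t\to T$, contrary to the maximality of $T$. So $T>T_0$. The last assertion is \eqref{formt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that \eqref{spec} holds with $\eps_n\leq1/(70nc_0)$, and rescale so that $\lambda_1=1$. Theorem \ref{C} applies with $\eps=\eps_n$ and $\kappa=1$, and $T_0\geq1$. By Lemma \ref{eig}, $\lambda'\geq-35c_0\eps_n\geq-\frac12$ at almost every time in $[0,1]$ at which $\lambda\leq1$. Hence $g(1)$ satisfies
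\[
\lambda_1\geq\tfrac12,\qquad |Rm|\leq(4n+8)\eps_n .
\]
If $\eps_n$ is small, \eqref{cheng} shows that the squared diameter of $g(1)$ is at most $4c(n)$. So $g(1)$ has $D^2\sup|Rm|\leq4c(n)(4n+8)\eps_n$, and for small $\eps_n$ the Gromov--Ruh Theorem applies.

Conversely, an infranil manifold has metrics with $D^2\sup|Rm|$ arbitrarily small. These satisfy $\lambda_1D^2\geq c'(n)>0$ by Section 2. Hence $\sup|Rm|\leq\eps_n\lambda_1$ for a suitable such metric, and \eqref{spec} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Decreasing $p$ or $N$ strengthens the statement, so we may assume $p<\infty$ and $n<N<2p+1$. Put $\nu=(n+N)/2$, and let $C_0=C_0(\nu)$ be as in Theorem \ref{BE}. Choose $L\geq2$ with
\begin{equation}\label{L}
2C_0(2L)^\nu\leq L^N,
\end{equation}
and set $A=\max\{L^N,4C_0\}$. Call a radius $r$ \emph{good} if for all $x$ and $\phi$,
\[
|B(x,Lr)|\leq L^N|B(x,r)|,\qquad\inf_c\int_{B(x,r)}(\phi-c)^2\leq4C_0r^2\int_{B(x,2r)}|\nabla\phi|^2 .
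\]
If all $r\leq\sigma$ are good, then $M$ is $A$-regular up to scale $\sigma$. Iterating the first inequality also gives $|B(x,R)|\leq A(R/r)^N|B(x,r)|$ for $r\leq R\leq\sigma$. So we must show that all $r\leq\rho$ are good.

The Ricci curvature of $g$ has some lower bound. By Theorem \ref{BE} with constant weight, all sufficiently small radii are therefore good. It remains to prove the following for a suitable $\delta=\delta(n,p,N)$:
\begin{center}
if $\sigma\leq\rho$ and all $r\leq\sigma$ are good, then all $r\leq2\sigma$ are good.
\end{center}

Rescale so that $\sigma=1$. Then the hypotheses of Lemma \ref{pot} hold with the constant $A$ above. With $K$ and $\delta_1$ from that lemma, set
\begin{gather*}
\Lambda=\max\Big\{\frac{(n-2)(\nu-2)}{\nu-n},\ 16L^2K\Big\},\\
\eta=\frac1{2L+1},\qquad\delta=\frac{\delta_1(n,A,N,p,\eta)}{2\Lambda}.
\end{gather*}
Choose a smooth $V$ with $Ric_-\leq V\leq Ric_-+\delta$. Then $U=\Lambda V$ has $[U]_{p,1}\leq\delta_1$. Let $v$ be given by Lemma \ref{pot}, and put
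\[
u=1+v,\qquad h=\Lambda^{-1}\log u,\qquad\tilde g=e^{2h}g,\qquad\tilde m=e^{2h}dv_g .
\]
By \eqref{veq}, $\Delta u+\Lambda Vu=Kv\leq Ku$. Equivalently,
\[
-\Delta h\geq V+\Lambda|\nabla h|^2-K/\Lambda .
\]
Since $h\geq0$, \eqref{time} and the choice of $\Lambda$ give
\[
\widetilde{Ric}_\nu\geq-(K/\Lambda)\,g\geq-(4L)^{-2}\tilde g .
\]
So Theorem \ref{BE} applies to $(\tilde g,\tilde m)$ for radii up to $4L$.

We now compare the two structures, using $1\leq e^h\leq e^{2h}\leq1+v$. Clearly $dv_g\leq\tilde m$ and $\tilde B(x,R)\subset B(x,R)$ for all $R$. A minimizing $g$-geodesic of length $\ell\leq2L$ splits into at most $2L+1$ pieces of length at most $1$. By \eqref{vest}, its $\tilde g$-length is at most $\ell+1$. Therefore
\[
B(x,R)\subset\tilde B(x,2R)\qquad\text{for }1\leq R\leq2L .
\]
Let $1\leq r\leq2$. By \eqref{vest} again,
\[
\tilde m(\tilde B(x,r))\leq\int_{B(x,r)}(1+v)\leq2|B(x,r)| .
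\]
Together with \eqref{L}, these facts give
\[
|B(x,Lr)|\leq\tilde m(\tilde B(x,2Lr))\leq C_0(2L)^\nu\,\tilde m(\tilde B(x,r))\leq L^N|B(x,r)| .
\]
Finally, by the second identity in \eqref{time},
\[
\inf_c\int_{B(x,r)}(\phi-c)^2\,dv_g\leq\inf_c\int_{\tilde B(x,2r)}(\phi-c)^2\,d\tilde m\leq4C_0r^2\int_{B(x,2r)}|\nabla\phi|^2\,dv_g .
\]
Thus $r$ is good.
\end{proof}

\begin{Prop}\label{reg}
For $q>1$ and $A\geq1$ there is $\eps=\eps(n,q,A)>0$ with the following property. If $(M,g)$ is $A$-regular up to scale $D$ and satisfies one of the conditions \eqref{either}, then $M$ is diffeomorphic to an infranil manifold.
\end{Prop}

\begin{proof}
We may assume $q<\infty$ and $D=1$, so that $\lambda_1\geq1/A$. By Theorem \ref{B} it suffices to prove
\begin{equation}\label{goal}
\int_M|Rm|\,\phi^2\leq C(n,q,A)\,\eps\int_M\big(|\nabla\phi|^2+\phi^2\big).
\end{equation}
Under the first condition in \eqref{either}, this is Lemma \ref{FP}.

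Assume the second condition, and put $a(x,r)=\fint_{B(x,r)}|Rm|$. For $\frac12\leq r\leq1$ every ball of radius $r$ has volume at least $|M|/A$, so Fubini's theorem gives $\fint_M|Rm|\leq A\fint_Ma(\cdot,r)$. Integrating against $r\,dr$, we get $\fint_M|Rm|\leq3A\eps$. Since $D=1$, doubling holds at all radii. Theorem \ref{gauss} then gives
\[
P_t|Rm|(x)\leq C\sum_{j\geq0}A^je^{-4^j/C}\,a(x,2^j\sqrt t)\qquad(0<t\leq1).
\]
Moreover,
\[
\int_0^1a(x,2^j\sqrt t)\,dt=2\cdot4^{-j}\int_0^{2^j}r\,a(x,r)\,dr\leq2\eps+\fint_M|Rm| .
\]
Hence $\int_0^1P_t|Rm|\,dt\leq C\eps$ everywhere. It is classical that a potential $U\geq0$ with $\int_0^1P_tU\,dt\leq\frac12$ satisfies $\int U\phi^2\leq\int(|\nabla\phi|^2+\phi^2)$; see \cite[Proposition 3.1]{CMT}. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Under either hypothesis on the Ricci curvature, $M$ is $A$-regular up to scale $D$, by Section 2 or by Theorem \ref{D}. Apply Proposition \ref{reg}.
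\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
1) We have $p>1$ and $[Ric_-]_p\leq c_0[Rm]_p$. So if $[Rm]_p$ is small, Theorem \ref{E} applies with $q=p$. The converse follows from $[Rm]_p\leq D^2\sup|Rm|$ and the Gromov--Ruh Theorem.

2) By monotonicity we may take $p=(n-1)/2$, and then $p>1$. Fix any metric $g_0$ on $M$, put $k=\sup|Rm(g_0)|$, and let $\theta>0$. Choose a smooth embedded closed curve $\Sigma$ which comes within $g_0$-distance $\theta$ of every point. Choose $\tau>0$ with $e^{-\tau}\operatorname{length}_{g_0}(\Sigma)\leq\theta$. Let $\zeta:\mathbb R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Put $\varrho=d_{g_0}(\cdot,\Sigma)$, and for large $T$ define
\[
w=\tau\,\zeta\Big(\frac1T\log\frac1\varrho\Big),\qquad g_T=e^{-2w}g_0 .
\]
Thus $w=0$ where $\varrho\geq e^{-T}$, and $w=\tau$ where $\varrho\leq e^{-2T}$. The metric $g_T$ is smooth, and
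\begin{equation}\label{bilip}
e^{-2\tau}g_0\leq g_T\leq g_0,\qquad\operatorname{diam}(g_T)\leq3\theta .
\end{equation}
In the rest of the proof, $C$ may depend on $g_0$, $\Sigma$, $\tau$ and $\zeta$, but not on $T$.

Near $\Sigma$ we have $|\nabla^2\varrho|\leq C/\varrho$, and hence $|\nabla^2w|+|\nabla w|^2\leq C/(T\varrho^2)$. The conformal transformation law gives
\[
|Rm(g_T)|_{g_T}\leq e^{2w}\big(k+c(n)(|\nabla^2w|+|\nabla w|^2)\big)\leq k+E_T,
\]
where
\[
E_T=C\,\mathbf 1_{\{\varrho\leq e^{-T}\}}+\frac C{T\varrho^2}\,\mathbf 1_{\{e^{-2T}\leq\varrho\leq e^{-T}\}} .
\]
Denote $g_0$-balls by $B_0$. Since $\Sigma$ is a compact embedded curve,
\[
|B_0(x,R)\cap\{\varrho\leq s\}|_{g_0}\leq CRs^{n-1}\qquad\text{for all }x\in M\text{ and }R,s>0 .
\]
We have $2p=n-1$. So each of the at most $T+2$ shells $\{e^{-j-1}\leq\varrho\leq e^{-j}\}$ that are needed contributes at most $CR$ to the integral of $\varrho^{-2p}$ over $B_0(x,R)$. It follows that
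\begin{equation}\label{ET}
\int_{B_0(x,R)}E_T^p\,dv_{g_0}\leq CR\big(e^{-(n-1)T}+T^{1-p}\big)\leq CR\,T^{1-p}.
\end{equation}

Let $r\leq\operatorname{diam}(g_T)$. By \eqref{bilip}, the $g_T$-ball $B$ of radius $r$ about $x$ lies between $B_0(x,r)$ and $B_0(x,e^\tau r)$, and its $g_T$-volume is at least $r^n/C$. So \eqref{ET} gives
\[
r^{2p}\fint_BE_T^p\,dv_{g_T}\leq Cr^{2p+1-n}\,T^{1-p}=CT^{1-p}.
\]
We conclude that
\[
[Rm(g_T)]_p\leq9\theta^2k+CT^{\frac1p-1}.
\]
This is arbitrarily small if we first take $\theta$ small and then $T$ large.
\end{proof}

\begin{Rem}\label{R1}
We verify \eqref{compare}. If the support of $\phi$ has volume at most $|M|/2$, then \eqref{sob} and H\"older's inequality give
\[
\|\phi\|_{\frac{2n}{n-2}}\leq(1-2^{-1/n})^{-1}C_S\|\nabla\phi\|_2 .
\]
The usual iteration with cut-off functions \cite[Section 3.1]{SC2} then shows that $|B(x,r)|\geq c(n)(r/C_S)^n$ whenever $|B(x,r)|\leq|M|/2$. There are two disjoint balls of radius $D/2$, so $|M|/2\geq c(n)(D/2C_S)^n$. Hence $|B(x,r)|\geq c(n)(r/2C_S)^n$ for all $r\leq D$, and \eqref{compare} follows.

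Now let $p<n/2$. On the standard flat torus take the conformal factor $e^{2w}$ with $w=\epsilon\sum_{i=1}^m\beta((x-x_i)/s)$. Here $\beta$ is a fixed bump function, $\epsilon$ is small, and the points $x_i$ are distinct. If $s$ is small enough in terms of these points, then $[Rm]_p\leq C\epsilon$ and $\|Rm\|_{n/2}\geq\epsilon m^{2/n}/C$, with $C$ independent of $m$. Since $C_S$ is never smaller than the Euclidean Sobolev constant, $\|Rm\|_{n/2}C_S^2\to\infty$ as $m\to\infty$.
\end{Rem}

\begin{Rem}\label{R2}
Let $n\geq4$. The metrics $g_T$ show that Theorem \ref{D} fails for $p\leq(n-1)/2$. Otherwise Proposition \ref{reg}, with $q=(n-1)/2$, would make every $n$-manifold infranil.

They also show that $\lambda_1$ cannot be replaced by $D^{-2}$ in Theorem \ref{B}. By \eqref{ET}, $[E_T]_{p,1}\to0$ with respect to $g_0$ as $T\to\infty$. Apply Lemma \ref{FP} to $g_0$ and use \eqref{bilip}. We find that $g_T$ satisfies
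\[
\int_M|Rm|\,\phi^2\leq\big(9\theta^2k+o(1)\big)\int_M\big(|\nabla\phi|^2+D^{-2}\phi^2\big)\qquad\text{as }T\to\infty .
\]
\end{Rem}

\appendix
\section{The Fefferman--Phong Inequality}

We prove Lemma \ref{FP} by a dyadic decomposition of both the potential and the spectrum. Rescale so that $\rho=1$. By \eqref{Pt}, $P_t(U^p)\leq C[U]_{p,1}^p\,t^{-p}$ for $0<t\leq1$. After dividing $U$ by a constant, it is enough to show that the bound
\[
P_t(U^p)\leq t^{-p}\qquad(0<t\leq1)
\]
implies $\int U\phi^2\leq C(p)\int(|\nabla\phi|^2+\phi^2)$.

For $j\geq0$ let $\Omega_j=\{4^j<U\leq4^{j+1}\}$. Then $P_t\mathbf 1_{\Omega_j}\leq(4^jt)^{-p}$ for $t\leq1$. Write $\phi=\sum_{k\geq0}\phi_k$, where $\phi_k$ is the spectral projection of $\phi$ for $1-\Delta$ and the interval $[4^k,4^{k+1})$. The numbers $a_k=2^k\|\phi_k\|_2$ satisfy
\[
\sum_ka_k^2\leq\int_M\big(|\nabla\phi|^2+\phi^2\big).
\]
With $t=4^{-k}$ we can write $\phi_k=P_t\psi_k$, where $\|\psi_k\|_2\leq e^4\|\phi_k\|_2$. By Jensen's inequality and the symmetry of $P_t$,
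\[
\int_{\Omega_j}\phi_k^2\leq\int_M\psi_k^2\,P_t\mathbf 1_{\Omega_j}\leq e^8\min\{1,4^{(k-j)p}\}\,\|\phi_k\|_2^2 .
\]
Put $\alpha=\min\{1,p-1\}>0$. We obtain
\[
2^j\|\phi\|_{L^2(\Omega_j)}\leq e^4\sum_k2^{-\alpha|j-k|}a_k .
\]
Young's inequality for convolutions on $\mathbb Z$ now gives
\[
\int_MU\phi^2\leq\int_M\phi^2+4\sum_j4^j\|\phi\|_{L^2(\Omega_j)}^2\leq C(p)\int_M\big(|\nabla\phi|^2+\phi^2\big).
\]
This proves Lemma \ref{FP}.

\end{document}
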